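# Exact WKB analysis and quantum cluster algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iwaki and Nakanishi showed that the Voros symbols of a Schrödinger equation mutate as cluster variables. They asked for a deeper reason why identities of Stokes automorphisms resemble those of the quantum dilogarithm. We answer this by quantizing their theory. The Schrödinger equation is replaced with the Belavin–Polyakov–Zamolodchikov equation on a punctured Riemann surface of any genus, whose potential is a differential operator on Teichmüller space. For every $q\in\mathbb C^\times$, and with no expansion in $q$, we prove that its Voros symbols generate a quantum torus. The generators are Borel summable in every saddle-free direction. Their sums are connection coefficients of the equation and satisfy the exchange relations of a quantum cluster algebra. The Stokes automorphism of a regular saddle trajectory is conjugation by the quantum dilogarithm.

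## 1. Introduction

This paper extends the exact WKB analysis to a Schrödinger equation whose potential is an operator, and shows that the resulting theory is governed by *quantum cluster algebras*.

The exact WKB analysis of Voros [Vor83] expresses the monodromy of a Schrödinger equation through Borel sums of divergent series called *Voros symbols*. Iwaki and Nakanishi [IN14] found that these mutate as cluster variables when the Stokes graph changes. Allegretti [All19] then identified the Borel sums with cluster coordinates of the monodromy. One consequence drawn in [IN14] is a family of identities of Stokes automorphisms, beginning with that of Delabaere, Dillinger and Pham [DDP93],
$$\mathfrak S_{\gamma_2}\mathfrak S_{\gamma_1}=\mathfrak S_{\gamma_1}\mathfrak S_{\gamma_1+\gamma_2}\mathfrak S_{\gamma_2}.\tag{1.1}$$
They have the same shape as identities of the quantum dilogarithm $\Psi_q(x)=\prod_{k\ge0}(1+q^{2k+1}x)$, such as [FK94]
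$$\Psi_q(Y_2)\Psi_q(Y_1)=\Psi_q(Y_1)\Psi_q(q^{-1}Y_1Y_2)\Psi_q(Y_2),\qquad Y_1Y_2=q^2Y_2Y_1.\tag{1.2}$$
A deeper explanation was left in [IN14] as a problem. The obstacle is that the Schrödinger equation has no parameter $q$, and its Voros symbols commute.

An equation that does have this parameter is that of Belavin, Polyakov and Zamolodchikov (BPZ) [BPZ84]. After a rescaling it reads
$$\bigl(\partial_z^2-\eta^2Q_0(z)+\epsilon D(z)+U(z)\bigr)\psi=0,\qquad q=e^{-\pi i\epsilon}.\tag{1.3}$$
Here $Q_0\,dz^2$ is a quadratic differential with double poles, $U$ is a function, and $D$ is a vector field in $z$ and in the moduli of the surface. At $\epsilon=0$ this is a Schrödinger equation of the kind studied in [IN14]. We fix any $\epsilon\ne0$ and let $\eta\to\infty$.

The operator $D$ is unbounded, so the scalar summability theorems [Nem21, Nik23] do not apply. However, it has order one. In an iteration, $k$ factors of $D$ cost $k!$, and $k$ ordered integrations along a trajectory return $1/k!$. This balance is why no expansion in $\epsilon$ is needed.

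Several earlier works are close to ours.

- Operators built from the monodromy of the BPZ equation are known in physics as Verlinde operators [AGGTV10, DGOT10, TV15]. Gaiotto [Gai14] introduced their versions for arcs and related them to skein relations and quantum Teichmüller theory. Section 3 is an analytic form of that picture, and its algebra follows Muller [Mul16].
- Noncommuting versions of the Voros symbols were proposed by Gaiotto, Moore and Neitzke [GMN13]. They are treated by skein methods in [NY20] and compared with conformal blocks in [HM26].
- Hao and Neitzke [HN24] build conformal blocks from Stokes graphs at central charge one. They list both other central charges and the link with Borel summation as open directions.
- Xu [Xu26] proves quantum exchange relations for Stokes matrices at an irregular singularity, over a formally completed algebra.

As far as we know, Borel summability of noncommuting Voros symbols at fixed $q$ has not been proved before. Two older ideas enter our proofs. One is Sato's use of differential operators of infinite order for theta functions [Sat73]. The other is the transformation kernel of scattering theory [Mar86].

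Our results are as follows.

*(a). Quantum exchange relations.* To each arc $\alpha$ between punctures we attach a connection coefficient $x_\alpha$ of the BPZ equation. It is an operator on germs of holomorphic functions on Teichmüller space. These operators satisfy the commutation and exchange relations of quantum cluster variables (Theorem 3.5).

*(b). Borel summability.* For each arc $\alpha$ in the triangulation of a saddle-free differential, the WKB expansion of (1.3) gives a formal operator $\hat x_\alpha$, the *quantum Voros symbol*. It is Borel summable, with sum $x_\alpha$ (Theorem 4.4). This is the first main result.

*(c). Stokes phenomenon.* Across a regular saddle trajectory, the Stokes automorphism is conjugation by $\Psi_q(\hat Y)$, where $\hat Y$ is the quantum Voros symbol of the saddle class (Theorem 5.1). This is the second main result. In particular, (1.1) and (1.2) are one identity, valid for the Stokes automorphisms of (1.3) at every $q$.

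| exact WKB analysis of (1.3) | quantum cluster algebra |
|---|---|
| saddle-free Stokes graph | quantum seed |
| Voros symbol of an arc | quantum $x$-variable |
| Voros symbol of a cycle | quantum $\hat y$-variable |
| local monodromy at a puncture | frozen variable |
| Stokes automorphism | conjugation by $\Psi_q$ |

We treat double poles and flips. Poles of higher order and the pops of [IN14] are not treated. Formulas involving inverses of Voros symbols are read after clearing denominators, and we do not claim that the inverses are Borel summable.

Section 2 sets up the equation, and Section 3 proves the exchange relations. Section 4 proves Borel summability, and Section 5 computes the Stokes automorphism. Section 6 gives two applications.

## 2. The quantum Schrödinger equation

In this section we define the BPZ system and the basic operations on its solutions.

### 2.1. The BPZ system

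Fix a closed oriented surface of genus $g$ with $n\ge1$ punctures, where $2g-2+n>0$. We work over a polydisc in its Teichmüller space, with coordinates $t=(t_k)$ and Riemann surfaces $\Sigma_t$. A *chart* is a local holomorphic function on the total space that is a coordinate on each fibre. For each puncture $p$ fix a chart $z_p$ vanishing at $p$.

For $\epsilon\in\mathbb C^\times$ put
$$c=13+6(\epsilon+\epsilon^{-1}),\qquad h=-\tfrac12-\tfrac34\epsilon,\qquad A^j=e^{-\pi i\epsilon j/2},\qquad q=A^2,$$
$$\Delta(\mu)=\frac{(1+\epsilon)^2/4-\mu^2}{\epsilon},\qquad \rho_\pm(\mu)=\frac{1+\epsilon}2\pm\mu .$$
Then
$$h+\rho_\pm(\mu)=\pm\mu-\epsilon/4,\qquad \Delta(\mu)+h+\rho_\pm(\mu)=\Delta(\mu\mp\epsilon/2).\tag{2.1}$$

Besides the punctures we mark finitely many movable points $z_j$, called *probes*. Each marked point carries a *framing*, that is, a nonzero tangent vector $v$. A local holomorphic function of these data has *weight* $\Delta$ at a point if it is homogeneous of degree $\Delta$ in the framing there. We use weight $h$ at each probe and weight $\Delta(\mu_p)$ at each puncture $p$, and we call $\mu_p$ the *momentum*. The framing at $p$ is always set to $\partial/\partial z_p$.

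By Kodaira–Spencer theory, the differential $dF$ of such a function is a quadratic differential on $\Sigma_t$ with at most double poles at the marked points. Given a family $R$ of projective connections, put $\mathsf TF=dF+\frac c{12}RF$. The one input we need from conformal field theory is the following.

**Theorem 2.1** (Virasoro uniformization [Kon87, BSch88]; see [FBZ04, Ch. 17]). *There is a holomorphic family $R$ of projective connections on $\Sigma_t$, for instance the Bergman connection, with the following property. Take any number of probes and replace the framings by formal coordinates. Then the Laurent coefficients of $\mathsf T$ at the marked points define mutually commuting representations of the Virasoro algebra with central charge $c$.*

Functions with given weights are the highest weight vectors of these representations. At a probe $z_i$,
$$\mathsf TF=\Bigl(\frac{hF}{(z-z_i)^2}+\frac{\partial_iF}{z-z_i}+L^{(i)}_{-2}F+O(z-z_i)\Bigr)dz^2 .$$
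Define the *BPZ operator* $B_i=\partial_i^2+\epsilon L^{(i)}_{-2}$.

We have $4h+2+3\epsilon=0$ and $6h+\epsilon(4h+c/2)=0$. Hence $L_{-1}^2+\epsilon L_{-2}$ sends highest weight vectors of weight $h$ to highest weight vectors of weight $h+2$. So $B_i$ is independent of the chart, it raises the weight at $z_i$ by two, and
$$B_iB_j=B_jB_i\qquad(i\ne j).\tag{2.2}$$
A *solution* is a germ annihilated by all the $B_i$. If there are no probes, it is an arbitrary germ in $t$.

Expanding $dF$ in charts gives
$$\mathsf T(z)=\sum_k\omega_k(z)\partial_{t_k}+\sum_j\bigl(a(z,z_j)\partial_j+h\,a'(z,z_j)\bigr)+\sum_p\Delta(\mu_p)\kappa_p(z)+\frac c{12}R(z).\tag{2.3}$$
Here $\omega_k$, $a(\cdot,z_j)$ and $\kappa_p$ correspond to the covectors $dt_k$, $dz_j$ and $d\log dz_p(v_p)$, and $a'(z,w)=\partial_wa(z,w)$. They have at most simple poles at the punctures, except that $\kappa_p=z^{-2}+O(z^{-1})$ at $p$. The difference $a(z,w)-(z-w)^{-1}$ is holomorphic near the diagonal.

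**Lemma 2.2.** *Let $w$ be a chart vanishing at $p$. For $z$ away from $p$, the function $a(z,w)$ is holomorphic at $w=0$ and vanishes there. If $w=z_p$, then $a'(z,0)=\kappa_p(z)$. For $z$ in the same chart as $w$,*
$$a(z,w)=\frac1{z-w}-\frac1z+\frac wz\,k(z,w),\qquad k\text{ holomorphic.}\tag{2.4}$$

*Proof.* Evaluating a quadratic differential at $z$ is pairing it with the Schiffer variation at $z$. This is a first order deformation that is trivial outside $z$ and fixes the punctures. Thus $a(z,\cdot)$ is the derivative of the chart function along it, which gives the first two claims.

It follows that $z(z-w)a(z,w)$ is holomorphic off the origin, hence holomorphic by Hartogs' theorem. It vanishes on $w=0$ and equals $w$ on $z=w$. This gives (2.4). ∎

A probe may be regarded as a puncture of weight $h=\Delta(\frac12+\epsilon)$ with chart $z-z_j$. So the lemma applies at every marked point.

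### 2.2. Continuation and Frobenius solutions

Single out one probe $z$, and denote all other variables by $\tau$. By (2.3) and (2.4), the equation $B_z\psi=0$ has the form
$$\partial_z^2\psi=K(z,\tau,\partial_z,\partial_\tau)\psi\tag{2.5}$$
away from the other marked points. Near a marked point $z=0$ of momentum $\mu$, it has the form
$$(\vartheta-\rho_+(\mu))(\vartheta-\rho_-(\mu))\psi=zK(z,\tau,\vartheta,\partial_\tau)\psi,\qquad\vartheta=z\partial_z .\tag{2.6}$$
In both cases $K$ has order one and holomorphic coefficients.

Let $E_r$ be the Banach space of bounded holomorphic functions on a polydisc of radius $r$. Let $K_1,\dots,K_k$ be first order operators whose coefficients are bounded by $N_1,\dots,N_k$. Cauchy's inequality, applied with $k$ equal losses of radius, gives
$$\|K_k\cdots K_1\|_{E_r\to E_{r-\delta}}\le(Ck/\delta)^kN_1\cdots N_k.\tag{2.7}$$

**Lemma 2.3.** *(a). Consider (2.5) on the product of a simply connected $z$-domain and a polydisc. Cauchy data holomorphic on the polydisc determine a unique solution on the whole product.*

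*(b). Let $2\mu\notin\mathbb Z$. For each germ $G(\tau)$ and each sign, (2.6) has a unique solution $z^{\rho_\pm}(G+O(z))$ with holomorphic bracket. Every solution of (2.6) is uniquely a sum of two such solutions.*

We call these *Frobenius solutions* with *leading coefficient* $G$.

*Proof.* (a). Remove the $\partial_z$ term of $K$ by a scalar gauge transformation. Along a path of length $L$, the $k$-th term of the Picard iteration is $O\bigl((Ck/\delta)^kL^{2k}/(2k)!\bigr)$ by (2.7). The series converges for every $\delta>0$. Uniqueness follows from the Taylor expansion in $z$.

(b). Write the equation as $\vartheta Y=(\rho+\sum_{j\ge1}z^jK_j)Y$. Here $\rho=\mathrm{diag}(\rho_+,\rho_-)$, and the $K_j$ are matrices of first order operators in $\tau$ with coefficients $O(C^j)$. The recursions
$$(k-\operatorname{ad}\rho)H_k=\sum_jK_jH_{k-j},\qquad(k-\operatorname{ad}\rho)\tilde H_k=-\sum_j\tilde H_{k-j}K_j,\qquad H_0=\tilde H_0=1,$$
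define mutually inverse series $H=\sum H_kz^k$ and $\tilde H=\sum\tilde H_kz^k$. They conjugate the system to $\vartheta Y=\rho Y$.

Each of $H_k$ and $\tilde H_k$ is a sum over the compositions of $k$. A composition with $l$ parts contributes $l$ first order operators and denominators of size at least $l!/C^l$. By (2.7), both have norm at most $(C/\delta)^k$ from $E_r$ to $E_{r-\delta}$. By (a), any solution $Y$ is holomorphic on one fixed polydisc for all small $z\neq0$. So $\tilde HY$ is defined, and it equals $z^\rho$ applied to a vector independent of $z$. ∎

Apply (a) to one probe at a time. It shows that a solution continues along every path on which $t$ is fixed and the framed probes move without collisions. The result depends only on the homotopy class of the path.

### 2.3. Creation and annihilation of probes

Until Definition 3.3 we assume $2\epsilon\notin\mathbb Z$. We also take the momenta to be *generic*, meaning $4\mu_p\notin\mathbb Z+\epsilon\mathbb Z$.

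**Lemma 2.4.** *Let $\Phi$ be a Frobenius solution of $B_z\Phi=0$ at a marked point $p$ of weight $\Delta$, with exponent $\rho$ and leading coefficient $G$. Give $G$ the weight $\Delta+h+\rho$ at $p$. Let $z'$ be a probe other than $z$ and $p$.*

*(a). $B_{z'}\Phi$ is the Frobenius solution with leading coefficient $B_{z'}G$.*

*(b). On solutions, the correspondence $G\leftrightarrow\Phi$ commutes with continuation in $z'$. It also commutes with taking Frobenius components and leading coefficients in $z'$ at marked points other than $z$ and $p$.*

*Proof.* By Lemma 2.2, the operator $z^{-\rho}B_{z'}z^\rho$ is holomorphic at $z=0$ and involves $\partial_z$ only through $z\partial_z$. Its restriction to $z=0$ is $B_{z'}$ for the weight $\Delta+h+\rho$. Together with (2.2) this gives (a).

For (b), apply Lemma 2.3 to this operator, with $z$ as a parameter near $0$. The operations in $z'$ preserve holomorphy at $z=0$ and commute with restriction to $z=0$. ∎

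Two colliding probes have the exponents $-\epsilon/2$ and $-2h=1+3\epsilon/2$. Write $\Phi=\Phi'+\Phi''$ for the corresponding decomposition of a solution. The exponents differ modulo $\mathbb Z$, so both terms are solutions.

**Lemma 2.5.** *The leading coefficient of $\Phi''$ does not depend on the point of collision. It is a solution with two probes fewer.*

*Proof.* Put $u=z_1-z_2$ and $\Phi''=u^{-2h}(F_0(z_2)+uF_1(z_2)+\cdots)$. The coefficients of $u^{-2h-1}$ in $B_1\Phi''=0$ and $B_2\Phi''=0$ give
$$(2+2\epsilon)F_1+\epsilon F_0'=0,\qquad(2+2\epsilon)(F_0'-F_1)+\epsilon F_0'=0 .$$
Their sum is $(2+4\epsilon)F_0'=0$, so $F_0'=0$. Since $F_0$ also has weight $0$ at $z_2$, this point drops out of (2.3). Now apply Lemma 2.4 (a). ∎

Let $\sigma$ exchange two nearby probes by a counterclockwise half turn, with their framings kept parallel. Comparing leading coefficients gives $\sigma\Phi'=A\Phi'$ and $\sigma\Phi''=-A^{-3}\Phi''$. Therefore
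$$\sigma-A^{-2}\sigma^{-1}=A-A^{-3}.\tag{2.8}$$

**Definition 2.6.** An *end* $e$ is a puncture $p$ together with an angle $\theta_e\in\mathbb R$.

The *creation operator* $s_e$ sends a solution $G$ of momentum $\mu_p$ to the solution
$$z^{\rho_+(\mu_p+\epsilon/2)}\,v^h\,(G+O(z)),\qquad z=z_p,$$
which has one more probe and momentum $\mu_p+\epsilon/2$. The new probe lies near $p$, with $\arg z=\arg v=\theta_e$.

Suppose that two probes are close together and their framings point at each other. At such positions write $\Phi''=|z_1-z_2|^{-2h}|v_1v_2|^h(F_0+O(z_1-z_2))$. The *annihilation operator* is
$$\cap\,\Phi=\frac{\Gamma(-\epsilon)}{\Gamma(-1-2\epsilon)}\,F_0 .$$

The prefactor in $\Phi''$ is the principal branch of $(-v_1v_2/(z_1-z_2)^2)^h$. So $\cap$ is symmetric in the two probes and independent of the chart. By Lemma 2.5 it is unchanged when the pair is moved or rotated.

By Lemma 2.4, operations performed at different places commute. We use this freely below.

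## 3. Connection operators and quantum seeds

We derive two local relations, and from them the relations of a quantum cluster algebra.

### 3.1. Two probes at a puncture

For two ends at the same puncture, put $x=(\theta_{e'}-\theta_e)/2\pi$ and
$$\Lambda(e,e')=\begin{cases}2\lfloor x\rfloor+1,&x\notin\mathbb Z,\\ 2x,&x\in\mathbb Z.\end{cases}$$
For ends at different punctures put $\Lambda(e,e')=0$. This function is skew-symmetric.

Let $M_p$ be multiplication by $e^{2\pi i\mu_p}$. For an end $e$ at $p$, (2.1) gives
$$s_eM_p=A^2M_ps_e,\qquad s_{e+2\pi}=AM_ps_e.\tag{3.1}$$

**Lemma 3.1.** *(a). If $e$ and $e'$ define different rays, then $s_es_{e'}=A^{\Lambda(e,e')}s_{e'}s_e$. The two sides are compared by moving the probes along their rays.*

*(b). Let $\Psi$ be a solution of momentum $\mu$ at $p$, with a probe on the ray of $e$ that is framed toward $p$. Write its $\rho_-$-component along the ray as $|z|^{\rho_-}|v|^h(G_e+O(z))$. Then*
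$$r_e\Psi:=\cap\,s_e\Psi=e^{i\theta_e(\mu+\epsilon/4)}\,\frac{\Gamma(1+2\mu+\epsilon)}{\Gamma(2\mu)}\,G_e.\tag{3.2}$$

*Proof.* Let $\Psi$ be a Frobenius solution in $z$ at $p$, with exponent $\rho=\rho_\pm(\mu)$ and leading coefficient $G$. Let $\Phi$ be a Frobenius solution in a second probe $z'$, with exponent $\rho'$ and leading coefficient $\Psi$. Put $u=z'/z$. By (2.4), in the variables $(u,z)$,
$$z^2B_{z'}=\partial_u^2+\epsilon\Bigl[\Bigl(\frac1{u-1}-\frac1u\Bigr)(z\partial_z-u\partial_u)-\frac{\partial_u}u+\frac\Delta{u^2}+\frac h{(u-1)^2}\Bigr]+O(z).$$
Here $\Delta$ is the weight of $\Phi$ at $p$, and the remainder involves $\partial_z$ only through $z\partial_z$.

Apply Lemma 2.3 in $u$, with $z$ as a parameter near $0$. Along every path in $\mathbb C\setminus\{0,1\}$ we get
$$\Phi=z^{\rho+\rho'}\bigl(f(u)G+O(z)\bigr),\tag{3.3}$$
with the bracket holomorphic at $z=0$. The same holds for the two Frobenius components at $u=1$. The function $f\sim u^{\rho'}$ solves the ordinary equation obtained by dropping $O(z)$ and replacing $z\partial_z$ by $\rho+\rho'$.

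Now let $\rho'=\rho_+(\mu+\epsilon/2)$. This ordinary equation is Fuchsian, with exponents $\rho_\pm(\mu+\epsilon/2)$ at $0$ and $-\epsilon/2$, $1+3\epsilon/2$ at $1$. At infinity the powers of $u$ are $\frac12+\epsilon\pm(\mu-\epsilon/2)$ if $\rho=\rho_+$, and $\frac12+\epsilon\pm(\mu+\epsilon/2)$ if $\rho=\rho_-$. Hence
$$f=u^{\rho'}(1-u)^{-\epsilon/2}\times\begin{cases}1,&\rho=\rho_+,\\ {}_2F_1(2\mu,-\epsilon;1+2\mu+\epsilon;u),&\rho=\rho_-.\end{cases}\tag{3.4}$$

(b). By (3.3), the coefficient $F_0$ in Definition 2.6 is $z^{\rho+\rho'+2h}$ times a function holomorphic at $z=0$. By Lemma 2.5 it is constant in $z$.

For $\rho=\rho_+$ the power is $2\mu\notin\mathbb Z$, so $F_0=0$. For $\rho=\rho_-$ the power is $0$, so $F_0$ is read off from $f$. By Gauss's connection formula, the coefficient of $(1-u)^{1+2\epsilon}$ in the hypergeometric function is
$$\frac{\Gamma(1+2\mu+\epsilon)\,\Gamma(-1-2\epsilon)}{\Gamma(2\mu)\,\Gamma(-\epsilon)}.$$
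The operator $s_e$ contributes the phase $e^{i\theta_e(\rho'+h)}$, where $\rho'+h=\mu+\epsilon/4$. This proves (3.2).

(a). Ends at different punctures are covered by Lemma 2.4. For ends at one puncture, (3.1) lets us assume $0<\theta_{e'}-\theta_e<2\pi$.

Continue $\Phi=s_{e'}s_eG$ to the zone $|z|\ll|z'|$ and decompose it there into four iterated Frobenius solutions. Each has the form (3.3) with the roles of the probes exchanged. For generic momenta, only the one with both exponents of type $\rho_+$ has the same total exponent as $\Phi$ modulo $\mathbb Z$. Hence $\Phi=s_es_{e'}G'$ for some $G'$.

By (3.4), the leading terms of the two expressions are $(zz')^{\rho'}(z-z')^{-\epsilon/2}G$ and $(zz')^{\rho'}(z'-z)^{-\epsilon/2}G'$. At $|z|=|z'|$ the branches are
$$\arg(z-z')=\tfrac12(\theta_e+\theta_{e'}-\pi),\qquad\arg(z'-z)=\tfrac12(\theta_e+\theta_{e'}+\pi).$$
Thus $G'=A^{-1}G$. ∎

### 3.2. Three probes in a disc

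From now on a moving probe is framed by its velocity.

Take a disc containing no marked points. On its boundary place probes $1,2,3$ and a point $4$ in counterclockwise order, with the probes framed by the inward normal. Let $C_{ij}$ be the following operation. First move probes $i$ and $j$ toward each other along a chord and annihilate them. Then move the third probe along a chord to the point $4$. Chords meet the boundary orthogonally.

**Lemma 3.2.** $C_{13}=A\,C_{12}+A^{-1}C_{23}$.

*Proof.* Let $C'_{13}$ be $C_{13}$ with its two steps in the opposite order. Identify the disc with the upper half plane, with the three probes on the real line and framed upward. Let $\sigma_i$ be the half turn of the $i$-th and $(i+1)$-st probes. In $\sigma_i$, the probe on the right passes first.

The point of annihilation may be slid along a chord, so
$$C_{12}\sigma_2=C_{13}=C_{23}\sigma_1^{-1},\qquad C_{12}\sigma_2^{-1}=C'_{13}=C_{23}\sigma_1 .$$
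By (2.8),
$$C_{13}-A^{-2}C'_{13}=(A-A^{-3})C_{12},\qquad C'_{13}-A^{-2}C_{13}=(A-A^{-3})C_{23}.$$
Eliminate $C'_{13}$, using $A^4\ne1$. ∎

### 3.3. Quantum exchange relations

An *arc* is an embedded path between punctures that runs along rays near its endpoints, together with a choice of ends $e,e'$ representing these rays.

**Definition 3.3.** The *connection operator* of an arc $\alpha$ is
$$x_\alpha=A^{-\Lambda(e',e)/2}\,\cap_\alpha\,s_{e'}s_e ,$$
where $\cap_\alpha$ moves the two probes toward each other along $\alpha$ and annihilates them.

By Lemma 3.1 (a) this is symmetric in $e$ and $e'$. It depends only on the isotopy class of the arc with its ends. Placing the point of annihilation near $e'$ gives
$$x_\alpha=A^{-\Lambda(e',e)/2}\;r_{e'}\circ(\text{continuation along }\alpha)\circ s_e.\tag{3.5}$$
So $x_\alpha$ is a connection coefficient between Frobenius solutions of the equation with one probe. Through (3.2), formula (3.5) defines it for *every* $\epsilon\ne0$, holomorphically in $\epsilon$.

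We let $x_\alpha$ act on functions of $(t,\mu)$. It acts on germs in $t$, and it shifts $\mu_p$ by $\frac\epsilon2\deg_p\alpha$, where $\deg_p\alpha$ is the number of ends of $\alpha$ at $p$.

Let $T$ be an ideal triangulation. Let $L_T$ be the lattice generated by symbols $\ell_p$ and by the arcs of $T$ with all choices of ends, subject to one rule: increasing an angle at $p$ by $2\pi$ adds $\ell_p$. It is free of rank $|T|+n$. It carries the skew form
$$\Lambda(\alpha,\beta)=\sum_{e\in\alpha,\ e'\in\beta}\Lambda(e,e'),\qquad\Lambda(\alpha,\ell_p)=2\deg_p\alpha,\qquad\Lambda(\ell_p,\ell_{p'})=0 .$$
Let $L_T^+$ be the monoid generated by the arcs and the $\pm\ell_p$.

In the universal cover, an arc $\alpha\in T$ is the diagonal $\alpha_{13}$ of a quadrilateral with vertices $1,2,3,4$ in counterclockwise order. At each vertex choose consecutive angles for the arcs of the quadrilateral. Put
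$$\lambda_+=\alpha_{12}+\alpha_{34},\qquad\lambda_-=\alpha_{23}+\alpha_{41},\qquad\gamma_\alpha=\lambda_+-\lambda_- .$$
The element $\gamma_\alpha$ does not depend on these choices.

**Lemma 3.4.** *For $\alpha,\beta\in T$ we have $\Lambda(\gamma_\alpha,\beta)=4\delta_{\alpha\beta}$ and $\Lambda(\gamma_\alpha,\ell_p)=0$.*

*Proof.* Let $e_1,e_2$ be consecutive ends of $T$ with $\theta_{e_1}<\theta_{e_2}$. For any end $e$ of $T$, the difference $\Lambda(e_1,e)-\Lambda(e_2,e)$ counts how many of $e_1,e_2$ have the same ray as $e$.

Let $[ij]$ be $1$ if $\alpha_{ij}$ is the arc $\beta$, and $0$ otherwise. The vertices $1,2,3,4$ contribute
$$[12]+2[13]+[41],\quad-[12]-[23],\quad[34]+2[13]+[23],\quad-[34]-[41]$$
to $\Lambda(\gamma_\alpha,\beta)$. The sum is $4[13]$. The second claim holds because $\deg_p\gamma_\alpha=0$. ∎

**Theorem 3.5.** *Let $\epsilon\in\mathbb C^\times$.*

*(a). There are operators $x^\lambda$ for $\lambda\in L_T^+$ such that $x^\alpha=x_\alpha$, $x^{\ell_p}=M_p$ and*
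$$x^\lambda x^{\lambda'}=A^{\Lambda(\lambda,\lambda')/2}x^{\lambda+\lambda'}.\tag{3.6}$$

*(b). Let $\alpha\in T$ be flippable, and let $\alpha'=\alpha_{24}$ be its flip, with angles between those of the adjacent sides. Then*
$$x_{\alpha'}x_\alpha=A^{\Lambda(\lambda_+,\alpha)/2}x^{\lambda_+}+A^{\Lambda(\lambda_-,\alpha)/2}x^{\lambda_-}.\tag{3.7}$$

In a quantum torus, (3.7) reads $x_{\alpha'}=x^{\lambda_+-\alpha}+x^{\lambda_--\alpha}$. Suppose that neither $T$ nor its flip has a self-folded triangle. Then Lemma 3.4 is the compatibility condition of Berenstein and Zelevinsky [BZ05], with the $M_p$ as frozen variables. Relation (3.7) is their quantum exchange relation, up to a frozen monomial.

*Proof.* By holomorphy in $\epsilon$ we may assume $2\epsilon\notin\mathbb Z$. For ends with distinct rays put
$$[s_{e_1}\cdots s_{e_k}]=A^{-\frac12\sum_{i<j}\Lambda(e_i,e_j)}s_{e_1}\cdots s_{e_k}.$$
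By Lemma 3.1 (a), this does not depend on the order of the ends. Take two arcs $\beta,\beta'$ whose four ends have distinct rays, and perform the four creations first. This gives
$$x_\beta x_{\beta'}=A^{\Lambda(\beta,\beta')/2}\cap_\beta\cap_{\beta'}[s_{e_1}s_{e_2}s_{e_3}s_{e_4}].\tag{3.8}$$

(a). For disjoint arcs, $\cap_\beta$ and $\cap_{\beta'}$ commute. So $x_\beta x_{\beta'}=A^{\Lambda(\beta,\beta')}x_{\beta'}x_\beta$. Together with (3.1), this shows that the symmetrically ordered monomials $x^\lambda$ are well defined and satisfy (3.6).

(b). Apply (3.8) to $\alpha'$ and $\alpha$, and move the four probes to a small disc around the crossing point. Apply Lemma 3.2, and annihilate the exiting probe with probe $4$.

The two resolutions of the crossing are pairs of disjoint arcs, isotopic to $\alpha_{12},\alpha_{34}$ and to $\alpha_{23},\alpha_{41}$. If two sides coincide they appear as parallel copies, which does not change $\Lambda$. By (3.8) and (3.6),
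$$x_{\alpha'}x_\alpha=A^{\Lambda(\alpha',\alpha)/2}\bigl(A\,x^{\lambda_+}+A^{-1}x^{\lambda_-}\bigr).$$
At the vertices $1$ and $3$, the ends of $\lambda_+$ immediately precede those of $\alpha$, and the ends of $\lambda_-$ immediately follow them. Hence $\Lambda(\lambda_\pm,\alpha)=\Lambda(\alpha',\alpha)\pm2$, which gives (3.7). ∎

## 4. Quantum Voros symbols

We now introduce the large parameter and prove Borel summability. Only the equation with one probe is needed here.

### 4.1. WKB solutions

Put $\mu=\eta m$ and conjugate all operators by $\exp(\eta^2\sum_k\xi_kt_k/\epsilon)$. Thus $\epsilon\partial_{t_k}$ becomes $\eta^2\xi_k+\epsilon\partial_{t_k}$. We keep the notation $x_\alpha$, and Theorem 3.5 is unchanged.

By (2.3), the BPZ equation takes the form (1.3), where $D$ and $U$ do not depend on $\eta$ and
$$\phi=Q_0\,dz^2=\sum_pm_p^2\kappa_p-\sum_k\xi_k\omega_k .$$
Every quadratic differential with double poles at the punctures arises in this way. We identify $\phi$ with the point $(t,\xi,m)$.

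Fix $\phi^0$ with simple zeros and all $m_p\ne0$, and assume that it is saddle-free. Then $\operatorname{Re}m_p\ne0$, and we choose the signs so that $\operatorname{Re}m_p>0$. All Stokes regions are horizontal strips. One trajectory from each strip gives an ideal triangulation $T=T(\phi^0)$ [BS15, Sections 3 and 10].

Near $p$, let $\zeta_p=z_p(1+O(z_p))$ be the chart in which $\phi=m_p^2\,d\zeta_p^2/\zeta_p^2$.

Let $\alpha\in T$ run from $p$ to $p'$, and let $J$ be a germ of a holomorphic function of $\phi$ at $\phi^0$. Let $w$ be the primitive of $\sqrt\phi$ along $\alpha$ with
$$w=m_p\log\zeta_p+J\ \text{ near }p,\qquad w=-m_{p'}\log\zeta_{p'}+J+Z_\alpha\ \text{ near }p'.$$
The branches of the logarithms are given by the ends of $\alpha$. The second formula defines the *regularized period* $Z_\alpha(\phi)$.

Adding a constant to $J$ affects nothing below. So we may assume that, at $\phi^0$, the line $w\in\mathbb R$ lies inside the strip of $\alpha$.

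**Lemma 4.1.** *There is $\delta>0$ such that, for $\phi$ near $\phi^0$, the function $w$ serves as a chart on $|\operatorname{Im}w|<\delta$. In this chart, a substitution $\psi=\Omega\,e^{\eta w}u$ turns (1.3) into*
$$u''+2\eta u'=V(w)u.\tag{4.1}$$
*Here $\Omega$ is a nowhere vanishing function, $V(w)$ is a first order operator in $t$, and neither depends on $\eta$. Near each end, $\zeta^{\epsilon/4}\Omega$ is a holomorphic unit in $\zeta$, and the coefficients of $V$ are holomorphic in $\zeta$ and vanish at $\zeta=0$.*

In particular, the coefficients of $V$ are bounded by $N(\operatorname{Re}w)$, where $N(x)=Ce^{-c_0|x|}$ with $c_0>0$.

*Proof.* On a compact part of $\alpha$, the first claim follows by continuity. Near $p$ we have $\zeta_p=e^{(w-J)/m_p}$. This decays exponentially as $\operatorname{Re}w\to-\infty$, because $\operatorname{Re}m_p>0$. The end $p'$ is symmetric.

In any chart, the equation depends on $\eta$ only through $\eta^2\phi$. In the chart $w$ this term is just $\eta^2$. Let $\Omega$ be the gauge factor that removes the $\partial_w$ term. This gives (4.1).

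Near $p$, write (2.6) in the chart $e^{w/m_p}$, in which $\phi$ is also in normal form. Passing to the chart $w$ multiplies $\psi$ by $e^{hw/m_p}$, up to a factor depending only on $m_p$. By (2.1) the equation becomes
$$\bigl((m_p\partial_w+\epsilon/4)^2-\eta^2m_p^2\bigr)\psi=\zeta_pK\psi,$$
where $K$ has order one in $\partial_w,\partial_t$ and is holomorphic in $\zeta_p$. The claims about $\Omega$ and $V$ follow. ∎

A *formal state* is a series $\eta^\nu e^{\eta J}\sum_{j\ge0}f_j\eta^{-j}$, where $J$ and the $f_j$ are germs at $\phi^0$. The shift $\mu\mapsto\mu+\epsilon/2$ acts on it as $m\mapsto m+\epsilon/2\eta$, by Taylor expansion.

For $u=\sum u_j\eta^{-j}$, equation (4.1) is the recursion
$$u_0'=0,\qquad2u_{j+1}'=Vu_j-u_j''.$$
Its solution is determined by the values at $w=-\infty$, and each $u_j$ is holomorphic in $\zeta$ at both ends. So a formal state $F$ determines a unique *WKB solution* along $\alpha$ of the form $\zeta_p^{\rho_+}(F+O(\zeta_p))$ near $p$. Near $p'$ it has the form $\zeta_{p'}^{\rho_-}(G+O(\zeta_{p'}))$, where $G$ is a formal state with exponent $J+Z_\alpha$.

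**Definition 4.2.** The *quantum Voros symbol* $\hat x_\alpha$ is the operator on formal states given by (3.5), with two replacements. The WKB solution replaces the Frobenius solution, and the Stirling series replaces the ratio of Gamma functions in (3.2).

For each $J$, the expression
$$\eta^{-1-\epsilon}e^{-\eta(J+Z_\alpha)}\,\hat x_\alpha\,e^{\eta J}\tag{4.2}$$
is a power series in $\eta^{-1}$ whose coefficients are differential operators. Its constant term is multiplication by a nowhere vanishing function. Hence $\hat x_\alpha$ is invertible.

At $\epsilon=0$ no derivatives occur. Then $\hat x_\alpha$ is a constant multiple of $\eta\sqrt{m_pm_{p'}}\,e^{\eta Z_\alpha}e^{W_\alpha}$, where $e^{W_\alpha}$ is the Voros symbol that [IN14] attaches to the lift of $\alpha$.

### 4.2. Borel summability

From now on, $E_r$ refers to polydiscs centred at $\phi^0$.

**Definition 4.3.** A series $\hat K=\sum K_j\eta^{-j}$ of differential operators is *Borel summable* if the following holds for all small $r$ and all $r'<r$. The Borel transform
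$$K^B(y)=\sum_{j\ge1}K_j\frac{y^{j-1}}{(j-1)!}$$
converges near $0$ in the operator norm from $E_r$ to $E_{r'}$. Moreover, it extends holomorphically, with at most exponential growth, to a half strip around $[0,\infty)$.

The *Borel sum* is $\mathcal S\hat K=K_0+\int_0^\infty e^{-\eta y}K^B(y)\,dy$, defined for $\operatorname{Re}\eta\gg0$.

The Borel sum has asymptotic expansion $\hat K$. Products correspond to convolutions, taken through an intermediate radius. Hence Borel summable series form an algebra, and $\mathcal S$ is multiplicative.

**Theorem 4.4.** *Let $\epsilon\in\mathbb C^\times$, let $\phi^0$ be saddle-free, and let $\alpha\in T(\phi^0)$. For every $J$, the series (4.2) is Borel summable, and its Borel sum is $\eta^{-1-\epsilon}e^{-\eta(J+Z_\alpha)}x_\alpha e^{\eta J}$. In short,*
$$\mathcal S\hat x_\alpha=x_\alpha .$$

At nongeneric momenta in this range, $x_\alpha$ is understood by holomorphic extension.

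*Proof.* *Step 1: iteration.* In terms of (4.1), the Frobenius solution at $p$ is the solution $u$ that is holomorphic in $\zeta_p$ and has a prescribed value $f$ at $\zeta_p=0$. For $\operatorname{Re}\eta>0$, two integrations give
$$u(w)=f+\frac12\int_0^\infty e^{-\eta y}\int_{-\infty}^wV(w'-y/2)\,u(w'-y/2)\,dw'\,dy .$$
Iterate this equation. In the $k$-th term, let $y$ be the sum of the $k$ Laplace variables, and write their partial sums as $\tau_jy$. The term becomes $\int_0^\infty e^{-\eta y}U_k(w,y)f\,dy$, where
$$U_k(w,y)=\frac{y^{k-1}}{2^k}\int d\tau_2\cdots d\tau_k\int dw_1\cdots dw_k\;V\Bigl(w_k-\frac{\tau_ky}2\Bigr)\cdots V\Bigl(w_1-\frac{\tau_1y}2\Bigr).\tag{4.3}$$
The domains of integration are
$$1=\tau_1\ge\tau_2\ge\dots\ge\tau_k\ge0,\qquad w_1<\dots<w_k<w .$$

*Step 2: the estimate.* These domains do not depend on $y$. So $U_k$ is holomorphic for $y$ in the half strip of points within $\delta$ of $[0,\infty)$. It is also holomorphic in $w$ for $|\operatorname{Im}w|<\delta/2$, if the $w_j$ run along the horizontal line through $w$. The value $w=+\infty$ is allowed.

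For $\operatorname{Re}y\ge0$, the real parts of the points $w_j-\tau_jy/2$ still increase with $j$. Therefore
$$\int\prod_jN\bigl(\operatorname{Re}(w_j-\tau_jy/2)\bigr)\,dw_1\cdots dw_k\le\frac{\|N\|_{L^1}^k}{k!}.$$
In the rest of the half strip we have $|y|<\delta$, and the same bound holds with $e^{c_0\delta}N$ in place of $N$.

The $\tau$-simplex has volume $1/(k-1)!$. By (2.7) and $k^k\le e^kk!$,
$$\|U_k(w,y)\|_{E_r\to E_{r'}}\le\frac{|y|^{k-1}}{(k-1)!}\cdot\frac1{k!}\Bigl(\frac{Ck}{r-r'}\Bigr)^k\le C_1^k\frac{|y|^{k-1}}{(k-1)!}.$$
Hence $U=\sum_{k\ge1}U_k$ is holomorphic and bounded by $C_1e^{C_1|y|}$, uniformly in $w$. By dominated convergence, $U(w,y)\to U(+\infty,y)$ locally uniformly in $y$.

*Step 3: identification.* For $\operatorname{Re}\eta>C_1$, the function $f+\int_0^\infty e^{-\eta y}U(w,y)f\,dy$ solves (4.1). For $w\ll0$, the same estimate shows that the remainder of the iteration tends to zero. So this function is the Frobenius solution, continued along $\alpha$.

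Its asymptotic expansion is uniform in $w$ on a strip, so it may be differentiated. The expansion therefore solves (4.1) formally, with value $f$ at $-\infty$. It is the WKB solution.

At $p'$, the $\rho_+$-component of $u$ is $O(e^{-2\eta w})$. So $u(+\infty)$ gives the leading coefficient of the $\rho_-$-component. Thus the operator $f\mapsto u(+\infty)$ is the Borel sum of its formal counterpart, with Borel transform $U(+\infty,y)$.

*Step 4: the remaining factors.* The operator in the theorem is a product of this one and factors of three kinds:

- nowhere vanishing functions independent of $\eta$;
- shifts of $m$ by $\epsilon/2\eta$, conjugated by exponentials such as $e^{\eta J}$, which are convergent series in $\eta^{-1}$;
- the function $\eta^{-1-\epsilon}\Gamma(1+2\eta m_{p'}+\epsilon)/\Gamma(2\eta m_{p'})$.

The last is the Borel sum of its Stirling series by Binet's formula, since $\operatorname{Re}m_{p'}>0$. Multiplicativity of $\mathcal S$ completes the proof. ∎

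### 4.3. The quantum Voros torus

Taking asymptotic expansions in Theorem 3.5 (a) shows that the $\hat x_\alpha$ and $M_p=e^{2\pi i\eta m_p}$ obey the same commutation relations. They are invertible. So we obtain monomials $\hat x^\lambda$ satisfying (3.6) for all $\lambda\in L_T$. The monomial $\hat x^\lambda$ raises the exponent of a state by $Z(\lambda)$, where $Z$ is additive, $Z(\alpha)=Z_\alpha$ and $Z(\ell_p)=2\pi im_p$.

Put $\hat Y_\alpha=\hat x^{\gamma_\alpha}$. This is the quantum Voros symbol of the cycle around the two zeros on the boundary of the strip of $\alpha$. By Lemma 3.4,
$$\hat Y_\alpha\hat x_\beta=q^{2\delta_{\alpha\beta}}\hat x_\beta\hat Y_\alpha.\tag{4.4}$$

Let $w_-$ and $w_+$ be the positions of the lower and upper zeros in the chart $w$. Split the period of each side of the quadrilateral at the zero in its triangle. This gives
$$Z(\gamma_\alpha)=2(w_--w_+),\qquad\text{so that}\qquad\operatorname{Im}Z(\gamma_\alpha)<0.\tag{4.5}$$

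Let $\mathcal P_T$ be the span of the $\hat x^\lambda$ with $\lambda\in L_T^+$.

**Corollary 4.5.** *The monomials $\hat x^\lambda$ for $\lambda\in L_T$ are linearly independent, so they span a quantum torus. Borel summation $\mathcal S\colon\hat x^\lambda\mapsto x^\lambda$ is an injective algebra homomorphism on $\mathcal P_T$.*

*Proof.* In a linear relation, commutators with the $\mu_p$ separate monomials of different degrees $\deg\lambda\in\mathbb Z^n$.

The degree map has rank $n$, because a signed sum of the sides of a triangle has degree $2$ at one vertex and $0$ elsewhere. So its kernel has rank $|T|$. The periods $Z(\gamma_\alpha)$ are local coordinates on the space of differentials [BS15, Proposition 4.9]. Hence the $\gamma_\alpha$ span the kernel over $\mathbb Q$, and $Z(\lambda)-Z(\lambda')$ is nonconstant for distinct $\lambda,\lambda'$ of the same degree. This proves the first claim.

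For the second, apply a relation among the $x^\lambda$ to the function $1$, at a point where the real parts of the $Z(\lambda)$ are distinct. As $\eta\to+\infty$, the dominant term cannot cancel. ∎

## 5. Mutation of quantum Voros symbols

We now combine Theorems 3.5 and 4.4 at a flip of the Stokes graph.

Suppose that $\phi^0$ has exactly one saddle trajectory, and that it joins two distinct zeros. Again take $\operatorname{Re}m_p>0$. For small $\theta>0$, the differentials $e^{\pm2i\theta}\phi^0$ are saddle-free. Their triangulations $T_\pm$ differ by one flip, from $\alpha\in T_+$ to $\alpha'\in T_-$ [IN14, Sections 3.3 and 6.3].

Apply Theorem 4.4 to these differentials, with $\eta$ replaced by $e^{\mp i\theta}\eta$. We obtain the Borel summations $\mathcal S_\pm$ on $\mathcal P_{T_\pm}$ in the directions $\pm\theta$. Both are valid for large real $\eta$.

Let $\mathbb V$ be the skew field of fractions of the quantum torus of $T_+$, and put $\hat Y=\hat Y_\alpha$. By (4.4), conjugation by $\Psi_q(\hat Y)$ acts by
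$$\mathfrak S\colon\quad\hat x_\alpha\mapsto\hat x_\alpha(1+q\hat Y)^{-1},\qquad\hat x_\beta\mapsto\hat x_\beta\ \ (\beta\in T_+,\ \beta\ne\alpha),\qquad M_p\mapsto M_p.\tag{5.1}$$
These formulas define an automorphism $\mathfrak S=\operatorname{Ad}\Psi_q(\hat Y)$ of $\mathbb V$ for every $q\in\mathbb C^\times$.

**Theorem 5.1** (Quantum Delabaere–Dillinger–Pham formula).

*(a). The arcs common to $T_+$ and $T_-$ have the same quantum Voros symbols on both sides, and $\hat x_{\alpha'}=\hat x^{\lambda_--\alpha}$. In particular $\mathcal P_{T_-}\subset\mathbb V$.*

*(b). We have*
$$\mathcal S_-=\mathcal S_+\circ\operatorname{Ad}\Psi_q(\hat Y).$$
*Precisely, let $P\in\mathcal P_{T_-}$ and let $k$ be large. Then $\mathfrak S(P)\hat x_\alpha^k$ lies in $\mathcal P_{T_+}$, and*
$$\mathcal S_-(P)\,\mathcal S_+(\hat x_\alpha)^k=\mathcal S_+\bigl(\mathfrak S(P)\hat x_\alpha^k\bigr).$$

*Proof.* (a). For a common arc $\beta$, both symbols are the asymptotic expansion of $x_\beta$ as $\eta\to+\infty$. So they agree.

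At $\phi^0$, the number $Z(\gamma_\alpha)$ is twice the period of the saddle trajectory, up to sign. So it is real and nonzero. Applying (4.5) to $e^{2i\theta}\phi^0$ gives $\operatorname{Im}(e^{i\theta}Z(\gamma_\alpha))<0$. Hence $Z(\gamma_\alpha)<0$.

Near $\phi^0$, the term $x^{\lambda_+}$ in (3.7) is therefore exponentially smaller than $x^{\lambda_-}$. All expansions hold in the operator norms from $E_r$ to $E_{r'}$, so they can be multiplied. We get
$$\hat x_{\alpha'}\hat x_\alpha=A^{\Lambda(\lambda_-,\alpha)/2}\hat x^{\lambda_-},$$
which is the claim.

(b). By Lemma 3.4, $\Lambda(\gamma_\alpha,\lambda_--\alpha)=-4$. So $\hat Y\hat x_{\alpha'}=q^{-2}\hat x_{\alpha'}\hat Y$, and
$$\mathfrak S(\hat x_{\alpha'})=\hat x_{\alpha'}(1+q^{-1}\hat Y)=\hat x^{\lambda_--\alpha}+\hat x^{\lambda_+-\alpha}.$$
Thus $\mathfrak S(\hat x_{\alpha'})\hat x_\alpha$ is a polynomial in the common symbols. By (3.7), its Borel sum is $x_{\alpha'}x_\alpha=\mathcal S_-(\hat x_{\alpha'})\mathcal S_+(\hat x_\alpha)$. This is the claim for $P=\hat x_{\alpha'}$.

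Powers of $\hat x_{\alpha'}$ follow by induction, because $\hat x_\alpha$ and $x_\alpha$ move past common monomials with the same powers of $A$. Finally, $\mathcal P_{T_-}$ is spanned by common monomials times such powers. ∎

So the Borel-summed symbols mutate as quantum cluster variables. The formal series account for the monomial part of the mutation, and the Stokes phenomenon accounts for the quantum dilogarithm. At $q=1$, (5.1) is the jump formula of [DDP93] used in [IN14].

## 6. Applications

### 6.1. The connection problem

The quantum Voros symbols of one Stokes graph determine the continuation of the Frobenius solutions $s_e$ along every path.

**Theorem 6.1.** *Let $\phi^0$ be saddle-free, and let $T=T(\phi^0)$. Continue a creation operator $s$ along any path into a triangle of $T$. Let $s_1,s_3$ be the creation operators at two vertices of that triangle. Then*
$$s\cdot\mathcal S\hat x^\lambda=s_1\cdot\mathcal SP_1+s_3\cdot\mathcal SP_3$$
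*for some $\lambda\in L_T^+$ and some $P_1,P_3\in\mathcal P_T$ with coefficients in $\mathbb Z[A^{\pm1/2}]$.*

*In particular, the connection operator of every arc $\beta$ is a Laurent polynomial in the Borel-summed quantum Voros symbols, in the sense that $x_\beta\,\mathcal S\hat x^\lambda\in\mathcal S\mathcal P_T$ for some $\lambda\in L_T^+$.*

*Proof.* In a triangle with vertices $1,2,3$, apply Lemma 3.2 to $s_1s_2s_3$. By Lemma 3.1 (a) we get
$$s_2\,x_{13}=c_1\,s_1\,x_{23}+c_3\,s_3\,x_{12},$$
where $c_1$ and $c_3$ are signed powers of $A^{1/2}$. This relation involves only one probe, so it extends to all $\epsilon$. Changing ends or framings changes its terms only by such constants and by right factors $M_p^{\pm1}$.

Lift the path to the universal cover and follow the triangles it crosses. In each triangle, use the relation to eliminate the vertex opposite the side through which the path leaves. The denominators are collected on the right by (3.6). This proves the first claim, since $x^\lambda=\mathcal S\hat x^\lambda$.

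For the second claim, let the vertex $1$ be the final end of $\beta$ and apply $r$ there. It kills $s_1$ and sends $s_3$ to a monomial. ∎

### 6.2. Stokes automorphisms and quantum dilogarithm identities

Let $\gamma\ne0$ be a nonnegative integer combination of the $\gamma_\alpha$, and put $\mathfrak S_\gamma=\operatorname{Ad}\Psi_q(\hat x^\gamma)$. By Theorem 5.1, these quantize the Stokes automorphisms for general cycles in [IN14, Section 8].

**Corollary 6.2.** *Let $0<|q|<1$. For such elements $\gamma_1,\dots,\gamma_k$ and signs $\varepsilon_j=\pm1$, the following are equivalent:*

*(i). $\mathfrak S_{\gamma_1}^{\varepsilon_1}\cdots\mathfrak S_{\gamma_k}^{\varepsilon_k}=\mathrm{id}$.*

*(ii). $\Psi_q(\hat x^{\gamma_1})^{\varepsilon_1}\cdots\Psi_q(\hat x^{\gamma_k})^{\varepsilon_k}=1$ as a power series in the $\hat Y_\alpha$.*

*Proof.* The automorphism in (i) is conjugation by the series in (ii). By (4.4), a power series in the $\hat Y_\alpha$ that commutes with every $\hat x_\beta$ is constant. The series in (ii) has constant term $1$. ∎

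Every period of a cluster algebra gives an identity (ii) that holds for all such $q$ [Kel11, KN11]. The corresponding identity (i) has Laurent polynomials in $q$ as its coefficients, so it persists at $q=1$. There it becomes the identity of Stokes automorphisms in [IN14, Section 8.3]. For the pentagon, (ii) is (1.2) and (i) is (1.1).
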